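\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\hy}{\widehat y}

\title{Multivariate Convex Regression with Adversarial Data:\\ Minimax Regret in Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

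\begin{document}
\maketitle

\begin{abstract}
We study online regression against Lipschitz convex functions of $d$ variables, and against differences of such functions, when neither the covariates nor the responses need follow a model. For $d\ge4$ we give a deterministic forecaster, with total runtime $O(T^2(d+\log T))$, whose regret on every sequence of length $T$ is at most $(d\log T)^CT^{1-2/d}$. The same forecaster has regret $(d\log T)^CT^{d/(d+4)}$ when the responses are noisy values of a function in the class, even at adaptively chosen covariates. Both bounds are minimax optimal up to the factor $(d\log T)^C$. A polynomial-time variant covers $d\le3$. The proofs rest on an approximation theorem: convex functions are optimally sparse in one fixed dictionary, made of sines and cosines on dyadic cubes. In particular, an ordinary Lasso that ignores convexity attains, on every design and up to the same factor, the minimax rate that convex least squares misses.
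\end{abstract}

\section{Introduction and Main Results}

We consider regression as a game with $T\ge3$ rounds. In round $t$ a covariate $x_t$ in the Euclidean unit ball $B_d$ is revealed, the forecaster announces $\hy_t$, and then the response $y_t$ is revealed. Both $x_t$ and $y_t$ may depend on everything that precedes them. Let $\mu_t$ be the conditional mean of $y_t$ given the past and $x_t$. We assume only the following normalization.

\begin{assumption}\label{Ass}
Almost surely, $|\mu_t|\le2$ and the conditional variance of $y_t$ is at most $1$.
\end{assumption}

The regret against a function $f$, and the level of misspecification of $f$, are
\[
R_T(f):=\E\sum_{t=1}^T\big[(\hy_t-y_t)^2-(f(x_t)-y_t)^2\big],
\qquad
\Delta(f)^2:=\frac1T\,\E\sum_{t=1}^T(f(x_t)-\mu_t)^2 .
\]
The regret is unchanged if $y_t$ is replaced by $\mu_t$. Two extreme cases are of special interest. In the \emph{adversarial} case, $(x_t,y_t)$ is an arbitrary sequence in $B_d\times[-2,2]$, so $\mu_t=y_t$. For a deterministic forecaster this covers adaptive opponents and comparators chosen in hindsight. In the \emph{well-specified} case $\Delta(f)=0$, and the regret is the cumulative squared estimation error. Our comparators come from two classes:
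\begin{enumerate}
\item $\cF$, the convex $1$-Lipschitz functions from $B_d$ to $[-1,1]$.
\item $\cD_L:=\{L(f-f'):f,f'\in\cF\}$, where $L\ge1$. This class contains $\cF$. For large enough $L$ it also contains any given function with Lipschitz gradient, and any given ReLU network.
\end{enumerate}

The statistical side of the problem is understood. The uniform metric entropy of $\cF$ is of order $\epsilon^{-d/2}$ \cite{Bro}. By the theory of Rakhlin and Sridharan \cite{RS}, the minimax adversarial regret is, up to logarithms, $T^{d/(d+4)}$ for $d\le3$ and $T^{1-2/d}$ for $d\ge4$. In the well-specified case it is $T^{d/(d+4)}$ for all $d$. For i.i.d.\ data one estimator attains both of the corresponding rates \cite{RST}. These general results are non-constructive or use nets of exponential size.

Efficient forecasters with optimal adversarial regret are known for isotropic smoothness classes \cite{GG,CGGG,LGW}. Applied to $\cF$ as a class of Lipschitz functions, they give $T^{1-1/d}$, up to logarithms, for $d\ge2$. The difficulty is anisotropy: a convex function is nearly affine on a small number of cells, but the cells may be thin and may point in any direction.

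The same difficulty appears with i.i.d.\ data. For $d\ge5$, convex least squares has risk of order $n^{-2/d}$ instead of the minimax $n^{-4/(d+4)}$ \cite{KGGS}, so faster ways of computing it, such as \cite{SB}, do not close the gap. Kur and Putterman \cite{KP}, whose work is our starting point, gave the first estimator that attains the minimax rate, up to logarithms, in polynomial time for fixed $d$. It examines about $n^{d+1}$ simplices and runs in time $n^{O(d)}$. It needs a correct model and a random design with a known density, bounded above and below. It also uses the convexity of the regression function minus an affine function, so it does not extend to $\cD_L$. For that class, penalized least squares was studied in \cite{SGKS}.

We show that minimax optimality can be reached efficiently with no model at all. Throughout, $C$ is an absolute constant, and runtime counts arithmetic operations, including evaluations of sine and cosine.

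\begin{theorem}\label{Thm:Main}
Let $d\ge4$. There is a deterministic forecaster, depending only on $d$ and $T$, with total runtime $O(T^2(d+\log T))$, such that under Assumption \ref{Ass}, for all $L\ge1$ and $f\in\cD_L$,
\begin{equation}\label{Eq:Main}
R_T(f)\le(d\log T)^C\Big\{(L^2T)^{\frac d{d+4}}+L\,T^{1-\frac2d}\,\Delta(f)^{1-\frac4d}\Big\}.
\end{equation}
Whatever the value of $\Delta(f)$, we also have $R_T(f)\le(d\log T)^CL\,T^{1-2/d}$.
\end{theorem}

\begin{theorem}\label{Thm:Low}
Let $d\le3$. There is a deterministic forecaster with runtime $T^C$ such that under Assumption \ref{Ass}, for all $f\in\cD_1$,
\[
R_T(f)\le(\log T)^C\,T^{\frac d{d+4}}.
\]
\end{theorem}

Thus, in every dimension, one efficient forecaster is optimal up to $(d\log T)^C$ in both extreme cases. The matching lower bounds hold already for $\cF$, with absolute constants (Appendix \ref{App:Lower}). To our knowledge, no polynomial-time forecaster was known to attain the optimal exponent with adversarial covariates for any $d\ge2$.

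Averaging over rounds gives an oracle inequality with leading constant one. Let $\widehat f_t(x)$ be the forecast that would be made in round $t$ if $x_t=x$, and let $\widehat f=n^{-1}\sum_{t\le n}\widehat f_t$. The next statement follows from Theorem \ref{Thm:Main} with $T=n$ and Jensen's inequality.

\begin{corollary}\label{Cor:Batch}
Let $d\ge4$, and let $n$ i.i.d.\ pairs satisfy Assumption \ref{Ass}, with an arbitrary unknown design distribution $\PP$ and regression function $f^*$. For every $f\in\cD_1$, with $\Delta=\|f-f^*\|_{L_2(\PP)}$,
\[
\E\|\widehat f-f^*\|_{L_2(\PP)}^2\le\Delta^2+(d\log n)^C\Big\{n^{-\frac4{d+4}}+n^{-\frac2d}\Delta^{1-\frac4d}\Big\}.
\]
\end{corollary}

Our forecaster makes no use of convexity. It works with a fixed dictionary $\cA$ of at most $T^2$ functions, each a sine or cosine restricted to a dyadic cube (Definition \ref{Def:Atoms}). Convexity enters only through Theorem \ref{Thm:Approx}, which says that every $f\in\cD_L$ has small coefficients in this dictionary. The same theorem shows that a textbook estimator solves the fixed-design problem.

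\begin{theorem}\label{Thm:Lasso}
Let $d\ge4$, $n\ge3$, and let $x_1,\dots,x_n\in B_d$ be arbitrary. Suppose $y_i=\mu_i+\xi_i$, where $|\mu_i|\le2$ and the $\xi_i$ are independent, centered and $1$-sub-Gaussian. Write $\|g\|^2=\sum_ig(x_i)^2$ and $\tau=\sqrt{2\log(2n^3)}$. Let $\cA$ be the dictionary for $T=n$, and let $\widehat g=\sum_a\widehat\beta_aa$, where $\widehat\beta$ minimizes
\[
\Big\|y-\sum_{a\in\cA}\beta_aa\Big\|^2+2\tau\sum_{a\in\cA}\|a\|\,|\beta_a|.
\]
With probability at least $1-1/n$, for all $L\ge1$ and $f\in\cD_L$, the excess error $\|\widehat g-\mu\|^2-\|f-\mu\|^2$ is at most the right side of \eqref{Eq:Main}, with $T=n$ and $\Delta(f)^2=\|f-\mu\|^2/n$.
\end{theorem}

Theorem \ref{Thm:Main} is proved in Section \ref{Sec:Proof}, using lemmas proved in Appendix \ref{App:Missing}. Theorems \ref{Thm:Low} and \ref{Thm:Lasso} are proved in Appendices \ref{App:Low} and \ref{App:Lasso}.

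\begin{remark}\mbox{}
\begin{enumerate}
\item Adaptive covariates are what contextual bandits require. Suppose there are $K$ actions with mean rewards in $\cD_1$, and run one forecaster per action. The reduction of Foster and Rakhlin \cite{FR} bounds the bandit regret by $O(\sqrt{KT\mathcal E})$, where $\mathcal E$ bounds the expected cumulative squared estimation error on the chosen actions. This gives regret $K(d\log T)^CT^{(d+2)/(d+4)}$ in polynomial time, for adversarial contexts.
\item Our procedures are improper: the functions $\widehat f_t$ and $\widehat g$ need not be convex. We do not know whether the factor $(d\log T)^C$ can be removed, and we do not claim that \eqref{Eq:Main} is sharp for intermediate values of $\Delta(f)$. The exponent $C$ is large, so the results are of theoretical interest.
\end{enumerate}
\end{remark}

\section{Proposed Forecaster of Theorem \ref{Thm:Main}}\label{Sec:Proof}

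\subsection{Notations and preliminaries}

The absolute constants $C,c$ may change from line to line, while $C_0,C_1,\dots$ are fixed. We write $|\cdot|$ for both the Euclidean norm and the volume. Set
\[
\lambda:=C_0\,d\,\lceil\log_2(2T)\rceil .
\]
Here $C_0$ is a large integer, chosen after all exponents of $\lambda$ have been fixed. Let $\cQ_j$ be the set of cubes $2^{-j}(k+[0,1)^d)$, $k\in\Z^d$, that meet $B_d$.

\begin{definition}\label{Def:Atoms}
The set $\cA_j$ of \emph{atoms of level $j$} consists of the functions
\[
\one_Q(x)\cos(2^j\langle m,x\rangle),\quad\one_Q(x)\sin(2^j\langle m,x\rangle),
\qquad Q\in\cQ_j,\quad m\in\Z^d,\quad|m|\le\lambda^{C_1}2^j .
\]
Let $Q(a)$ be the cube of the atom $a$. For a coefficient vector $\beta$ indexed by $\cA_j$, put
\[
\|\beta\|_{1,2}^2:=\sum_{Q\in\cQ_j}\Big(\sum_{a:\,Q(a)=Q}|\beta_a|\Big)^2 .
\]
\end{definition}

The constant $C_1$ is fixed in Lemma \ref{Lem:Fourier}. This norm is useful because of the Cauchy--Schwarz inequality: if $T_Q\ge0$ and $\sum_{Q\in\cQ_j}T_Q\le T$, then
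\begin{equation}\label{Eq:CS}
\sum_{a\in\cA_j}|\beta_a|\sqrt{T_{Q(a)}}\le\sqrt T\,\|\beta\|_{1,2}.
\end{equation}
The right side does not depend on how the covariates are distributed among the cubes.

A \emph{test} is a measurable function $\phi:B_d\times[-2,2]\to[-1,1]$ that is affine in its second argument. Algorithm \ref{Alg} makes the residuals nearly uncorrelated with each test in a finite set $\Phi$. It is a form of defensive forecasting \cite{VTS}, with second-order multiplicative weights as in \cite{CMS} and with Catoni's function \cite{Cat} to allow for heavy tails.

\begin{algorithm}[ht]
\caption{Forecasting against a finite set $\Phi$ of tests}\label{Alg}
\begin{algorithmic}
\State $w_{\phi,\eta}\gets1$ for each $\phi\in\Phi$ and each rate $\eta\in\{2^{-i}/10:\ 0\le i\le\lceil\log_2T\rceil\}$
\For{$t=1,\dots,T$}
\State Receive $x_t$ and form the affine function $W(v)=\sum_{\phi,\eta}w_{\phi,\eta}\,\eta\,\phi(x_t,v)$
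\State Predict $\hy_t=2$ if $W(2)\ge0$; otherwise $\hy_t=-2$ if $W(-2)\le0$; otherwise the root of $W$
\State Receive $y_t$
\State For each $(\phi,\eta)$, with $z=\eta\,\phi(x_t,\hy_t)$, multiply $w_{\phi,\eta}$ by $1+z(y_t-\hy_t)+\frac{z^2}2\big((y_t-\hy_t)^2-25\big)$
\EndFor
\end{algorithmic}
\end{algorithm}

From now on, $r_t:=\mu_t-\hy_t$, and $T_Q$ is the expected number of rounds with $x_t\in Q$.

\begin{lemma}\label{Lem:Forecast}
Let $N$ be the number of pairs $(\phi,\eta)$, and write $\phi_t=\phi(x_t,\hy_t)$. For every pair,
\begin{equation}\label{Eq:Second}
\E\sum_t\phi_tr_t\le\frac{\log N}\eta+63\,\eta\,\E\sum_t\phi_t^2 .
\end{equation}
If $\phi(x,v)$ vanishes for $x$ outside a set $Q$, then
\begin{equation}\label{Eq:Local}
\E\sum_t\phi_tr_t\le C\sqrt{T_Q}\,\log N .
\end{equation}
\end{lemma}

\subsection{Proof of Theorem \ref{Thm:Main}}

The main ingredient is the following approximation theorem.

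\begin{theorem}\label{Thm:Approx}
Let $d\ge1$, $0\le J\le\log_2T$ and $f\in\cD_L$. There are linear combinations $g_j$ of the atoms in $\cA_j$, with coefficient vectors $\beta^{(j)}$, $0\le j\le J$, such that
\[
\|\beta^{(j)}\|_{1,2}\le\lambda^{Cd}L\,2^{j(d-4)/2}
\qquad\text{and}\qquad
\sup_{B_d}\Big|f-\sum_{j\le I}g_j\Big|\le C\lambda L\,4^{-I}\quad\text{for every }0\le I\le J.
\]
\end{theorem}

\paragraph{The forecaster.}
Put $C_2=C_1+1$, and let $J$ be the largest integer with $(\lambda^{C_2}2^J)^d\le T$. Let $\cA$ be the union of the $\cA_j$ with $0\le j\le J$; it is empty if $J<0$. We run Algorithm \ref{Alg} with the tests $\pm a(x)$, $a\in\cA$, and the one further test $-v/2$.

A point lies in one cube of each level, so the number of atoms that are nonzero at it is at most $\sum_{j\le J}2(3\lambda^{C_1}2^j)^d\le T$. Each level has at most $(3\cdot2^J)^d\le T$ cubes. Hence $|\cA|\le T^2$ and $\log N\le\lambda$. Only the atoms that are nonzero at $x_t$ take part in round $t$, so a round costs $O(T(d+\log T))$ operations.

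\paragraph{The regret.}
Fix $f\in\cD_L$, and write $\Delta=\Delta(f)$ and $R=R_T(f)$. Expanding the squares gives
\begin{equation}\label{Eq:Identity}
R=2\,\E\sum_tr_t\,(f(x_t)-\hy_t)-\E\sum_t(f(x_t)-\hy_t)^2 .
\end{equation}
Fix $0\le I\le J$. Put $h=4^{-I}$ and $g=\sum_{j\le I}g_j$, and let $\epsilon=C\lambda Lh$ be the bound on $|f-g|$ from Theorem \ref{Thm:Approx}. Apply \eqref{Eq:Local} to the test $-v/2$ and to each atom, taken with the sign of its coefficient. By \eqref{Eq:CS}, and because $d\ge4$,
\[
\E\sum_tr_t\,(g(x_t)-\hy_t)\le C\lambda\sqrt T\Big(1+\sum_{j\le I}\|\beta^{(j)}\|_{1,2}\Big)\le\lambda^{Cd}L\sqrt T\,h^{1-d/4}.
\]
Since $r_t=(\mu_t-f(x_t))+(f(x_t)-\hy_t)$, the remainder satisfies
\[
2r_t\,(f(x_t)-g(x_t))\le2\epsilon\,|\mu_t-f(x_t)|+\epsilon^2+(f(x_t)-\hy_t)^2 .
\]
The last term cancels the negative term in \eqref{Eq:Identity}. Therefore, for some $C_3$ and every $h\in\{4^{-I}:0\le I\le J\}$,
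\begin{equation}\label{Eq:Tradeoff}
R\le\lambda^CT\,Lh\,(Lh+\Delta)+\lambda^{C_3d}L\sqrt T\,h^{1-d/4}.
\end{equation}
We also have the trivial bound $R\le(16-\Delta^2)T$.

\paragraph{Choosing the scale.}
Put
\[
\theta_0=(L^dT^{-2})^{1/(d+4)},\qquad\theta=\max\{\Delta,\theta_0\},\qquad h_0=(T\theta^2)^{-2/d}.
\]
Then $Lh_0\le\theta$. Moreover $TLh_0\theta=LT^{1-2/d}\theta^{1-4/d}$ is the larger of the two terms in braces in \eqref{Eq:Main}.

If $\theta>4$, then either $\Delta>4$ and $R<0$, or $\theta_0>4$. In the latter case $(L^2T)^{d/(d+4)}=T\theta_0^2\ge16T$ and $LT^{1-2/d}\ge4T$, so both assertions of the theorem are trivial. If $\theta\le4$, both assertions follow from the bound $R\le\lambda^CTLh_0\theta$, which we now prove.

Let $C_4=\max\{4C_3,2C_2+1\}$. If $\lambda^{C_4}h_0>1$, then $TLh_0\theta\ge TL^2h_0^2\ge\lambda^{-2C_4}T$, and the trivial bound suffices. Otherwise, the maximality of $J$ and the inequality $h_0\ge T^{-2/d}/4$ give
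\[
4^{-J}<4\lambda^{2C_2}T^{-2/d}\le\lambda^{C_4}h_0\le1 .
\]
So we may use \eqref{Eq:Tradeoff} with some $h\in[\lambda^{C_4}h_0,\,4\lambda^{C_4}h_0]$. Its first term is at most $\lambda^CTLh_0\theta$. Since $h_0^{-d/4}=\sqrt T\,\theta$ and $C_4\ge4C_3$, its second term is at most $TLh\theta\le4\lambda^{C_4}TLh_0\theta$. This proves Theorem \ref{Thm:Main}. \qed

\subsection{On Theorem \ref{Thm:Approx}: why a fixed dictionary suffices}

At accuracy $h=4^{-j}$, a convex function is nearly affine on about $h^{-d/2}$ ellipsoids, which can be taken to have diameter at most $\sqrt h$. An ellipsoid, like a simplex, has order $d^2$ parameters, and enumerating such cells is what makes the approach of \cite{KP} expensive. Two observations remove the need to find the cells.

First, the $L_1$ norm of the Fourier transform is invariant under affine changes of variables. A smooth bump on any ellipsoid, however thin, is therefore a combination of plane waves with bounded total weight. A plane wave has only $d$ parameters.

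Second, the numbers of bumps in the cubes of side $\sqrt h$ are \emph{square} summable. The ellipsoids are balls for the Hessian $H$ of a smooth convex function $U$, so a cube $Q$ contains about $\int_Q\sqrt{\det H}$ of them. The square of this number is at most $|Q|\int_Q\det H$, and the integrals $\int_Q\det H$ add up to the volume of the range of $\nabla U$. Together with \eqref{Eq:CS}, this is what makes the design irrelevant.

Several tools are borrowed. The Fourier $L_1$ norm as a measure of statistical complexity is due to Barron \cite{Bar}. The scaling of our atoms, with wavelength down to the square of the window size, is that of wave atoms \cite{DY}. We smooth by a logarithmic Laplace transform. Its self-concordance was proved by Bubeck and Eldan \cite{BE}, and the integral of its Hessian determinant was used by Klartag \cite{Kla}. The ellipsoids play the role of the Macbeath regions used in convex approximation \cite{AFM}, and the partition of unity is of the kind associated with a slowly varying metric \cite[Section 1.4]{Hor}.

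\begin{thebibliography}{99}\small
\bibitem{AFM} S. Arya, G. D. da Fonseca and D. M. Mount. Economical convex coverings and applications. arXiv:2303.08349, 2023.
\bibitem{Bar} A. R. Barron. Universal approximation bounds for superpositions of a sigmoidal function. \emph{IEEE Trans. Inform. Theory}, 1993.
\bibitem{Bro} E. M. Bronshtein. $\varepsilon$-entropy of convex sets and functions. \emph{Siberian Math. J.}, 1976.
\bibitem{BE} S. Bubeck and R. Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. \emph{COLT}, 2015.
\bibitem{Cat} O. Catoni. Challenging the empirical mean and empirical variance: a deviation study. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 2012.
\bibitem{CGGG} N. Cesa-Bianchi, P. Gaillard, C. Gentile and S. Gerchinovitz. Algorithmic chaining and the role of partial feedback in online nonparametric learning. \emph{COLT}, 2017.
\bibitem{CMS} N. Cesa-Bianchi, Y. Mansour and G. Stoltz. Improved second-order bounds for prediction with expert advice. \emph{Machine Learning}, 2007.
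\bibitem{DY} L. Demanet and L. Ying. Wave atoms and sparsity of oscillatory patterns. \emph{Appl. Comput. Harmon. Anal.}, 2007.
\bibitem{FR} D. J. Foster and A. Rakhlin. Beyond UCB: optimal and efficient contextual bandits with regression oracles. \emph{ICML}, 2020.
\bibitem{GG} P. Gaillard and S. Gerchinovitz. A chaining algorithm for online nonparametric regression. \emph{COLT}, 2015.
\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem{Kla} B. Klartag. On convex perturbations with a bounded isotropic constant. \emph{Geom. Funct. Anal.}, 2006.
\bibitem{KLT} V. Koltchinskii, K. Lounici and A. B. Tsybakov. Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. \emph{Ann. Statist.}, 2011.
\bibitem{KGGS} G. Kur, F. Gao, A. Guntuboyina and B. Sen. Convex regression in multidimensions: suboptimality of least squares estimators. arXiv:2006.02044, 2020.
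\bibitem{KP} G. Kur and E. Putterman. An efficient minimax optimal estimator for multivariate convex regression. arXiv:2205.03368, 2022.
\bibitem{LGW} P. Liautaud, P. Gaillard and O. Wintenberger. Minimax-optimal and locally-adaptive online nonparametric regression. arXiv:2410.03363, 2024.
\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 2007.
\bibitem{NN} Y. Nesterov and A. Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem{RS} A. Rakhlin and K. Sridharan. Online non-parametric regression. \emph{COLT}, 2014.
\bibitem{RST} A. Rakhlin, K. Sridharan and A. B. Tsybakov. Empirical entropy, minimax regret and minimax risk. \emph{Bernoulli}, 2017.
\bibitem{SB} A. Senapati and J. Blanchet. Convex regression at scale: geometry-preserving constraint sparsification. arXiv:2611.01744, 2026.
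\bibitem{SGKS} A. Siahkamari, A. Gangrade, B. Kulis and V. Saligrama. Piecewise linear regression via a difference of convex functions. \emph{ICML}, 2020.
\bibitem{VTS} V. Vovk, A. Takemura and G. Shafer. Defensive forecasting. \emph{AISTATS}, 2005.
\end{thebibliography}

\appendix

\section{Definitions and Preliminaries}\label{App:Def}

We write $\partial_v^k$ for the $k$-th derivative in the direction $v$. The proofs use two published facts.

\paragraph{Log-concave moments.}
Linear images of log-concave random vectors are log-concave, and a real log-concave random variable $X$ satisfies $(\E|X|^k)^{1/k}\le2k\,\E|X|$ for all integers $k\ge1$ \cite[Section 5]{LV}.

Suppose that $X$ is also centered with variance one. For complex $|\zeta|\le1/(6e)$ we then have $|\E e^{\zeta X}-1|\le\sum_{k\ge1}(2e|\zeta|)^k\le1/2$. Cauchy's estimate for $\log\E e^{\zeta X}$ bounds the $k$-th cumulant by $k!\,(6e)^k$. By scaling, the cumulants of any real log-concave $X$ satisfy
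\begin{equation}\label{Eq:Cumulant}
|\kappa_k(X)|\le(Ck)^k\operatorname{Var}(X)^{k/2},\qquad k\ge2.
\end{equation}

\paragraph{Self-concordance.}
Let $U$ be smooth on $\R^d$ with positive definite Hessian, and put $\|v\|_x^2=\partial_v^2U(x)$. Suppose $|\partial_v^3U(x)|\le2M\|v\|_x^3$ for all $x,v$. If $s=M\|x-y\|_y<1$, then for all $v$ \cite[Theorem 2.1.1]{NN}
\begin{equation}\label{Eq:NN}
(1-s)\|v\|_y\le\|v\|_x\le(1-s)^{-1}\|v\|_y .
\end{equation}

\section{Proofs of Missing Parts}\label{App:Missing}

\subsection{Proof of Lemma \ref{Lem:Forecast}}

Fix a pair $(\phi,\eta)$ and a round $t$. Put $z=\eta\phi_t$ and $s=z(y_t-\hy_t)$, so that $|z|\le1/10$. Since $1+s+s^2/2\ge1/2$, the update factor satisfies
\[
1+s+\tfrac12s^2-\tfrac{25}2z^2\ge(1+s+\tfrac12s^2)(1-25z^2)>0 .
\]
The conditional second moment of $y_t-\hy_t$ is at most $17$, so the conditional mean of this factor is at most $1+zr_t$. The conditional expected increase of the total weight is therefore at most $W(\hy_t)\,r_t$. This is nonpositive, by the choice of $\hy_t$ and because $|\mu_t|\le2$. Hence each final weight $w$ satisfies $\E\log w\le\log\E w\le\log N$.

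On the other hand, $(1+s+s^2/2)(1-s+s^2/2)\ge1$, so
\[
\log(1+s+s^2/2)\ge-\log(1-s+s^2/2)\ge s-s^2/2 .
\]
Also $\log(1-25z^2)\ge-50z^2$. The logarithm of the update factor thus has conditional mean at least $zr_t-63z^2$. Summing over $t$ proves \eqref{Eq:Second}.

If $T_Q\ge1$, then \eqref{Eq:Local} follows by taking the rate with $10\eta\sqrt{T_Q}\in(1/2,1]$. If $T_Q<1$, its left side is at most $4T_Q\le4\sqrt{T_Q}$. \qed

\subsection{Proof of Theorem \ref{Thm:Approx}}\label{App:Approx}

Throughout, $0\le j\le J\le\log_2T$, so that $\lambda\ge C_0d(J+1)$.

\paragraph{Step 1: smoothing.}
Extend $f\in\cF$ to a convex $1$-Lipschitz function on $\R^d$ by $x\mapsto\min_{x'\in B_d}\{f(x')+|x-x'|\}$. Define
\[
f^\circ(z)=\max_{|x|\le2}\{\langle z,x\rangle-f(x)\},
\qquad
u_j(x)=\log\frac1{|B_d|}\int_{B_d}\exp\big(4^j(\langle z,x\rangle-f^\circ(z))\big)\,dz .
\]

\begin{lemma}\label{Lem:Smooth}
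The function $u_j$ is smooth and has the following properties.
\begin{enumerate}
\item[(i)] $0\le f-4^{-j}u_j\le\lambda4^{-j}$ on $2B_d$.
\item[(ii)] $|\nabla u_j|\le4^j$ and $0\preceq\nabla^2u_j\preceq16^j\,\mathrm{Id}$ on $\R^d$.
\item[(iii)] $|\partial_v^ku_j|\le(Ck)^k(\partial_v^2u_j)^{k/2}$ on $\R^d$, for all $v$ and all $k\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|x|\le2$. The function $z\mapsto\langle z,x\rangle-f^\circ(z)$ is $4$-Lipschitz and is at most $f(x)$. It equals $f(x)$ at any subgradient $z_0$ of $f$ at $x$, and $z_0\in B_d$. Hence it is at least $f(x)-8\cdot4^{-j}$ on the subset $(1-4^{-j})z_0+4^{-j}B_d$ of $B_d$, which has relative volume $4^{-jd}$. It follows that
\[
4^jf(x)-8-jd\log4\le u_j(x)\le4^jf(x),
\]
which gives (i).

For any $x$, the function $s\mapsto u_j(x+sv)-u_j(x)$ is the cumulant generating function of $4^j\langle Z,v\rangle$. Here $Z$ has density on $B_d$ proportional to the integrand defining $u_j(x)$. Part (ii) holds because $|Z|\le1$. The density of $Z$ is log-concave because $f^\circ$ is convex, so (iii) is \eqref{Eq:Cumulant}.
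\end{proof}

\paragraph{Step 2: the local norms.}
Fix $j$. Let each of $u,u'$ be either zero or a function as in Lemma \ref{Lem:Smooth}, of level at most $j$. They may come from different members of $\cF$. Put
\[
U(x)=u(x)+u'(x)+4^j|x|^2/2,\qquad H=\nabla^2U,\qquad\|v\|_x^2=\langle v,H(x)v\rangle .
\]
The map $\nabla U$ is injective and sends $2B_d$ into $4^{j+1}B_d$. By part (ii) and a change of variables,
\begin{equation}\label{Eq:Hessian}
4^j\,\mathrm{Id}\preceq H\preceq3\cdot16^j\,\mathrm{Id},
\qquad
\int_{2B_d}\det H\le8^d\,4^{jd}.
\end{equation}
By part (iii) with $k=3$, inequality \eqref{Eq:NN} applies with an absolute constant $M$. So there is $\delta=c/d\le1/8$ such that
\begin{equation}\label{Eq:Slow}
\|x-y\|_y\le2\delta\quad\Longrightarrow\quad(1+1/d)^{-1}\|v\|_y\le\|v\|_x\le(1+1/d)\|v\|_y\quad\text{for all }v.
\end{equation}
Define ellipsoids and a measure by
\[
E_y=\{x:\|x-y\|_y\le\delta\},\qquad E_y^+=\{x:\|x-y\|_y\le2\delta\},\qquad\nu(dy)=dy/|E_y| .
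\]
The ellipsoid $E_y^+$ lies within Euclidean distance $2^{-j}/4$ of $y$. Since $|B_d|\ge(2/\sqrt d)^d$,
\begin{equation}\label{Eq:Nu}
|E_y|^{-1}=|B_d|^{-1}\delta^{-d}\sqrt{\det H(y)}\le\lambda^{Cd}\sqrt{\det H(y)} .
\end{equation}
If $x\in E_y^+$ or $y\in E_x^+$, then \eqref{Eq:Slow} gives $e^{-1}\le|E_y|/|E_x|\le e$. Also, $x\in E_y$ implies $\|x-y\|_x\le(1+1/d)\delta$, and similarly for $E_y^+$. Hence, for every $x$,
\begin{equation}\label{Eq:Overlap}
\nu\{y:x\in E_y\}\le e^2,\qquad\nu\{y:x\in E_y^+\}\le2^de^2 .
\end{equation}

\paragraph{Step 3: a partition of unity.}
Put $p=\lambda^2$. Call a $C^p$ function $G$ \emph{tame} on a set if, at all points $x$ of the set,
\[
|\partial_v^kG(x)|\le\lambda^{C(k+1)}\|v\|_x^k\qquad\text{for all $v$ and all }0\le k\le p .
\]
Here $C$ is an absolute constant, which will be enlarged only a bounded number of times.

A product of two tame functions is tame, by Leibniz's rule. If $G$ is tame and $|\Psi^{(k)}|\le\lambda^{C(k+1)}$ on its range for all $k\le p$, then $\Psi\circ G$ is tame. Indeed, Fa\`a di Bruno's formula for the $k$-th derivative has one term for each partition of a $k$-element set, and there are at most $p^k$ of these. In particular, $1/G$ is tame if $G$ is tame and bounded below by a positive absolute constant.

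\begin{lemma}\label{Lem:Partition}
There are functions $b_y\ge0$, $y\in\R^d$, tame on $\R^d$ and jointly continuous in $(x,y)$, such that $b_y$ vanishes outside $E_y$ and $\int b_y(x)\,\nu(dy)=1$ for every $x$.
\end{lemma}

\begin{proof}
Let $\psi$ be the indicator of $(-\infty,1-\frac1{4d}]$, convolved with $p+1$ uniform densities on $[-s,s]$, where $s=\frac1{4d(p+1)}$. Then $\psi$ is $C^p$, equals $1$ on $(-\infty,1-\frac1{2d}]$, vanishes on $[1,\infty)$, and satisfies $|\psi^{(k)}|\le s^{-k}$ for $k\le p$. Put
\[
\psi_y(x)=\psi\big(\|x-y\|_y^2/\delta^2\big),\qquad\Lambda(x)=\int\psi_y(x)\,\nu(dy).
\]
By \eqref{Eq:Slow}, the quadratic inside $\psi$ is tame on $E_y$. So $\psi_y$ is tame, and it vanishes with its derivatives outside $E_y$. Differentiating under the integral and using the first bound in \eqref{Eq:Overlap} shows that $\Lambda$ is tame.

By \eqref{Eq:Slow}, we have $\psi_y(x)=1$ whenever
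\[
\|x-y\|_x\le\delta\,(1-\tfrac1{2d})^{1/2}(1+\tfrac1d)^{-1}.
\]
These $y$ fill a set of volume at least $e^{-2}|E_x|$, on which $|E_y|\le e|E_x|$. Thus $\Lambda\ge e^{-3}$, and $b_y=\psi_y/\Lambda$ has the required properties.
\end{proof}

\paragraph{Step 4: expanding one bump.}

\begin{lemma}\label{Lem:Fourier}
Let $b$ be tame and vanish outside $E_y$. There is a linear combination $\pi$ of the functions $\cos(2^j\langle m,x\rangle)$ and $\sin(2^j\langle m,x\rangle)$, $|m|\le\lambda^{C_1}2^j$, whose coefficients have $\ell_1$ norm at most $\lambda^{Cd}$, and such that
\[
|b-\pi|\le\lambda^{Cd}\,2^{-p}\qquad\text{on }y+2^{-j}[-3,3]^d .
\]
\end{lemma}

\begin{proof}
Expand $b$ in a Fourier series on the cube with center $y$ and side $P=2\pi2^{-j}$. This cube contains $y+2^{-j}[-3,3]^d$, and hence contains $E_y$ in its interior. The coefficients are $c_m=P^{-d}\,\widehat b(2^jm)$, where $\widehat b(\omega)=\int b(x)e^{-i\langle\omega,x\rangle}dx$.

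Let $\|\cdot\|_*$ be the norm dual to $\|\cdot\|_y$. Given $\omega$, choose $v$ with $\|v\|_y=1$ and $\langle\omega,v\rangle=\|\omega\|_*$, and integrate by parts $p$ times in the direction $v$. By tameness and \eqref{Eq:Slow}, there is $K=\lambda^C\ge\sqrt d$ such that
\[
|\widehat b(\omega)|\le K\,|E_y|\,\min\{1,K/\|\omega\|_*\}^p .
\]

Let $n(s)$ be the number of $m\in\Z^d$ with $\|2^jm\|_*\le s$. By \eqref{Eq:Hessian}, $\|\omega\|_*\le2^{-j}|\omega|$. So for $s\ge\sqrt d$, the disjoint cubes of side $2^j$ centered at these points lie in $\{\|\omega\|_*\le2s\}$. Comparing volumes gives
\[
n(s)\le2^{-jd}\,|B_d|\,(2s)^d\sqrt{\det H(y)},
\qquad\text{so that}\qquad
P^{-d}|E_y|\,n(s)\le|B_d|^2(\delta s/\pi)^d\le s^d .
\]

Therefore the frequencies with $\|2^jm\|_*\le2K$ contribute at most $K(2K)^d$ to $\sum|c_m|$. For $i\ge1$, those with $2^iK<\|2^jm\|_*\le2^{i+1}K$ contribute at most $K2^{-ip}(2^{i+1}K)^d$. The sum of these bounds over $i\ge1$ is at most $\lambda^{Cd}2^{-p}$. In particular, the series converges absolutely.

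Finally, \eqref{Eq:Hessian} shows that $\|2^jm\|_*\le2K$ implies $|m|\le4K2^j$. Choose $C_1$ with $\lambda^{C_1}\ge4K$, and let $\pi$ be the partial sum over $|m|\le\lambda^{C_1}2^j$.
\end{proof}

\paragraph{Step 5: adding the bumps.}
Let $Y=\{y:E_y\cap B_d\ne\emptyset\}$. For $y\in Y$ we have $E_y\subset\frac32B_d$.

\begin{lemma}\label{Lem:Glue}
Let $G_y(x)$ be smooth in $x$ and jointly continuous, and suppose that $G_y$ is tame on $E_y$ for each $y\in Y$. Then, on $B_d$, the function
\[
x\mapsto4^{-j}\int_Yb_y(x)\,G_y(x)\,\nu(dy)
\]
is within $4^{-J}/(J+1)$ of a combination of atoms in $\cA_j$ whose coefficients satisfy $\|\beta\|_{1,2}\le\lambda^{Cd}2^{j(d-4)/2}$.
\end{lemma}

\begin{proof}
Let $\pi_y$ be the Fourier partial sum that Lemma \ref{Lem:Fourier} assigns to $b_yG_y$. Fix $Q\in\cQ_j$, and let $Q^+$ be the concentric cube of three times the side. Only the set $Y_Q=\{y\in Y:E_y\cap Q\ne\emptyset\}$ contributes to the integral on $Q$. This set lies in $Q^+\cap2B_d$, and $Q\subset y+2^{-j}[-3,3]^d$ for each $y\in Y_Q$.

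On $Q$, use the approximation $4^{-j}\int_{Y_Q}\pi_y\,\nu(dy)$. Its coefficients have $\ell_1$ norm at most
\[
S_Q:=\lambda^{Cd}\,4^{-j}\,\nu(Q^+\cap2B_d),
\]
and its error is at most $2^{-p}S_Q$. By \eqref{Eq:Nu} and Cauchy--Schwarz,
\[
S_Q^2\le\lambda^{Cd}\,16^{-j}\,(3\cdot2^{-j})^d\int_{Q^+\cap2B_d}\det H .
\]
Each point lies in at most $3^d$ of the cubes $Q^+$. Hence \eqref{Eq:Hessian} gives
\[
\sum_QS_Q^2\le\lambda^{Cd}\,16^{-j}\,2^{-jd}\,4^{jd}=\lambda^{Cd}\,2^{j(d-4)} .
\]
In particular, the error is at most $2^{-\lambda^2}\lambda^{Cd}2^{Jd/2}$. Since $\lambda\ge C_0d(J+1)$, this is at most $4^{-J}/(J+1)$ once $C_0$ is large enough.
\end{proof}

\paragraph{Deriving the theorem.}
By linearity it suffices to treat $f\in\cF$. Put $u_{-1}=0$. At level $j$, use Steps 2--5 with $u=u_j$ and $u'=u_{j-1}$, and let
\[
G=u_j-4u_{j-1},\qquad\text{so that}\qquad4^{-j}G=4^{-j}u_j-4^{-(j-1)}u_{j-1}.
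\]
We check that $G$ is tame on $\frac32B_d$. By Lemma \ref{Lem:Smooth}(i), $|G|\le4\lambda$ on $2B_d$; for $j=0$ we also use that $|f|\le2$ there. By part (iii), $|\partial_v^kG(x)|\le5(Ck)^k\|v\|_x^k$ for $k\ge2$.

For the first derivative, let $x\in\frac32B_d$ and $\|v\|_x=1$. The segment from $x$ to $x+\delta v$ lies in $2B_d$, and $|\partial_v^2G|\le16$ on it by \eqref{Eq:Slow}. Taylor's formula then gives $|\partial_vG(x)|\le8\lambda/\delta+8\delta$. So $G$ is tame.

On $B_d$ we have $G=\int_Yb_yG\,\nu(dy)$. Lemma \ref{Lem:Glue} therefore supplies $g_j$ with the required coefficient bound and with
\begin{equation}\label{Eq:Layer}
\sup_{B_d}\big|g_j-(4^{-j}u_j-4^{-(j-1)}u_{j-1})\big|\le4^{-J}/(J+1).
\end{equation}
Summing over $j\le I$ shows that $\sum_{j\le I}g_j$ is within $4^{-J}$ of $4^{-I}u_I$. By Lemma \ref{Lem:Smooth}(i), that function is within $\lambda4^{-I}$ of $f$. \qed

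\section{Proof of Theorem \ref{Thm:Low}}\label{App:Low}

When $d\le3$, the coarse levels in Theorem \ref{Thm:Approx} would cost $\sqrt T$, which is too much. We replace them by tests that depend on the forecast. These tests enumerate ellipsoids, which is affordable because $d$ is bounded.

\paragraph{The forecaster.}
Let $J=\lfloor\log_2T\rfloor$ and $I=\lfloor(\log_2T)/(d+4)\rfloor$. We use two finite families.
\begin{itemize}
\item $\mathcal L$ is a $1/T$-net, in the uniform norm on $B_d$, of the affine functions bounded by $3\lambda$ on $B_d$.
\item $\mathcal E$ consists of the ellipsoids $\{x:\langle x-y',H'(x-y')\rangle\le2\delta^2\}$. Here $y'\in2B_d$, the matrix $H'$ is positive definite with entries at most $4\cdot16^I$ in absolute value, and all entries of $y'$ and $H'$ are multiples of $c/T$.
\end{itemize}
Run Algorithm \ref{Alg} with the tests $\pm a(x)$, for the atoms $a$ of levels $I,\dots,J$, and the tests
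\begin{equation}\label{Eq:LowTests}
\pm\lambda^{-2}\,\one_E(x)\,\chi(2^I\langle m,x\rangle)\,(\ell(x)-v),
\qquad E\in\mathcal E,\quad\ell\in\mathcal L,\quad\chi\in\{\cos,\sin\},\quad|m|\le\lambda^{C_1}2^I .
\end{equation}
There are at most $T^C$ tests, so the runtime is $T^C$ and $\log N\le C\lambda$.

\paragraph{Decomposition.}
Write $f=f'-f''$ with $f',f''\in\cF$. Let $u,u'$ be their smoothings of level $I$, and put $F=4^{-I}(u-u')$. Use Steps 2--5 of Appendix \ref{App:Approx} with $j=I$ and these $u,u'$. Let $\ell_y$ be the tangent affine function of $F$ at $y$. On $B_d$,
\begin{equation}\label{Eq:Split}
f-v=(f-F)+\int_Yb_y\,(F-\ell_y)\,\nu(dy)+\int_Yb_y\,(\ell_y-v)\,\nu(dy).
\end{equation}
For each of the three terms, we evaluate at $(x,v)=(x_t,\hy_t)$, multiply by $r_t$, sum over $t$, and bound the expectation.

\paragraph{The first two terms.}
By \eqref{Eq:Layer} and Lemma \ref{Lem:Smooth}(i), $f-F$ is within $C\lambda4^{-J}$ of a combination of atoms of levels $I<j\le J$. Its coefficients obey the bounds of Theorem \ref{Thm:Approx}.

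The function $G_y=4^I(F-\ell_y)$ vanishes to first order at $y$, and its Hessian lies between $-H$ and $H$. By \eqref{Eq:Slow}, $|G_y(x)|\le C$ and $|\partial_vG_y(x)|\le C\|v\|_x$ on $E_y^+$. With Lemma \ref{Lem:Smooth}(iii), this shows that $G_y$ is tame on $E_y$. So Lemma \ref{Lem:Glue} applies to the second term.

By \eqref{Eq:Local} and \eqref{Eq:CS}, and because $d<4$, the two terms together contribute at most
\[
\lambda^C\sqrt T\sum_{j\ge I}2^{j(d-4)/2}+C\lambda T4^{-J}\le\lambda^CT^{d/(d+4)}.
\]

\paragraph{The third term.}
Fix $y\in Y$, and round $y$ and $H(y)$ to the grid defining $\mathcal E$. By \eqref{Eq:Hessian} and $4^I\le T$, for small enough $c$ this gives $E\in\mathcal E$ with $E_y\subset E\subset E_y^+$. Since $|F(y)|\le4+2\lambda$ and $|\nabla F|\le2$, we can choose $\ell\in\mathcal L$ within $1/T$ of $\ell_y$. On $E\cap B_d$ we then have $|\ell-f|\le\lambda^24^{-I}$. Let $\pi_y$ be the partial sum that Lemma \ref{Lem:Fourier} assigns to $b_y$.

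By \eqref{Eq:Overlap}, replacing $b_y(\ell_y-v)$ by $\one_E\,\pi_y\,(\ell-v)$ changes the third term of \eqref{Eq:Split} by at most $\lambda^C/T$. The new function is a combination of the tests \eqref{Eq:LowTests} with total weight at most $\lambda^C$. So for every rate $\eta$, inequality \eqref{Eq:Second} gives
\[
\E\sum_tr_t\,\one_E(x_t)\,\pi_y(x_t)\,(\ell(x_t)-\hy_t)
\le\lambda^C\Big(\frac1\eta+\eta\,\E\sum_t\one_{E_y^+}(x_t)\big[(f(x_t)-\hy_t)^2+16^{-I}\big]\Big).
\]
Now integrate over $y\in Y$. By \eqref{Eq:Nu}, \eqref{Eq:Hessian} and Cauchy--Schwarz, $\nu(Y)\le\lambda^C2^{Id}$. Put $D=\E\sum_t(f(x_t)-\hy_t)^2$. Using \eqref{Eq:Overlap} again, we find that for some $C_5\ge1$ the third term contributes at most
\[
\lambda^{C_5}\big(2^{Id}/\eta+\eta D+\eta T16^{-I}+1\big).
\]
Choose the rate with $\lambda^{C_5}\eta\in(1/4,1/2]$. Such a rate exists unless $T\le\lambda^{C_5}$, and in that case the theorem follows from $R_T(f)\le16T$. Both $2^{Id}$ and $T16^{-I}$ are of order $T^{d/(d+4)}$. Altogether,
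\[
\E\sum_tr_t\,(f(x_t)-\hy_t)\le D/2+\lambda^CT^{d/(d+4)},
\]
and \eqref{Eq:Identity} completes the proof. \qed

\section{Proof of Theorem \ref{Thm:Lasso}}\label{App:Lasso}

We use the standard slow-rate argument for the Lasso; see, for example, \cite{KLT}. Since $|\cA|\le n^2$, with probability at least $1-1/n$ we have $|\sum_i\xi_ia(x_i)|\le\tau\|a\|$ for all $a\in\cA$. On this event, the optimality of $\widehat\beta$ gives, for every $g=\sum_a\beta_aa$,
\[
\|\widehat g-\mu\|^2\le\|g-\mu\|^2+2\tau\sum_a\|a\|\big(|\widehat\beta_a-\beta_a|+|\beta_a|-|\widehat\beta_a|\big)
\le\|g-\mu\|^2+4\tau\sum_a\|a\|\,|\beta_a| .
\]
Let $R=\|\widehat g-\mu\|^2-\|f-\mu\|^2$ and $\Delta=\Delta(f)$. Taking $g=0$ gives $R\le(4-\Delta^2)n$.

Next take $g=\sum_{j\le I}g_j$ from Theorem \ref{Thm:Approx}, with $h=4^{-I}$ and $\epsilon=C\lambda Lh$. Then
\[
\|g-\mu\|^2\le\|f-\mu\|^2+2n\epsilon\Delta+n\epsilon^2 .
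\]
Since $\|a\|^2$ is at most the number of design points in $Q(a)$, inequality \eqref{Eq:CS} bounds the penalty term by $\lambda^{Cd}L\sqrt n\,h^{1-d/4}$. Thus $R$ satisfies \eqref{Eq:Tradeoff} with $T=n$. The choice of scale in Section \ref{Sec:Proof} finishes the proof. \qed

\section{Lower Bounds}\label{App:Lower}

The following constructions are standard. We include them to show that the lower bounds hold with absolute constants.

Let $k\ge1$ and $\rho=k^{-1/d}$. By a volume argument, $B_d$ contains points $z_1,\dots,z_k$ at mutual distances at least $\rho$. For independent uniform signs $\varepsilon_1,\dots,\varepsilon_k$, put
\[
f_\varepsilon(x)=\max\Big\{-1,\ \max_{s\le k}\big(\langle z_s,x\rangle-\tfrac12|z_s|^2+\tfrac14\varepsilon_s\rho^2\big)\Big\}.
\]
Then $f_\varepsilon\in\cF$, and $f_\varepsilon(z_s)=\frac12|z_s|^2+\frac14\varepsilon_s\rho^2$ for every $s$.

\paragraph{Adversarial case.}
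Take $k=T$, $x_t=z_t$ and $y_t=\frac12|z_t|^2+\varepsilon_t$. Every forecaster has expected loss at least $1$ in each round, while $f_\varepsilon$ has loss $(1-\rho^2/4)^2$. So for some choice of signs the regret is at least $T\rho^2/4=T^{1-2/d}/4$.

\paragraph{Well-specified case.}
Take $k=\lceil T^{d/(d+4)}\rceil$ and present the points cyclically. Let $y_t\in\{-1,1\}$ have mean $f_\varepsilon(x_t)$, which lies in $[-\frac14,\frac34]$. Each point appears at most $2T/k$ times. The Kullback--Leibler divergence between the laws of the responses at $z_s$ under the two values of $\varepsilon_s$ is therefore at most $C\rho^4T/k\le C$. By the two-point testing bound, every forecast has expected squared estimation error at least $c\rho^4$. The regret is thus at least $cT\rho^4\ge cT^{d/(d+4)}$. Since the responses are bounded, this lower bound holds in the adversarial case as well.

\end{document}
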